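\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fT}{\mathfrak T}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Hitchin components, soap films, and Mirzakhani volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In rank at least two, the quotient of a Hitchin component by the mapping-class group has infinite Goldman volume. We regularize it by an invariant action, following Chekhov's treatment of crowned surfaces. For a closed surface of genus $g$ and any split real simple group $G$ of rank at least two, we prove that the representations admitting an equivariant surface of area at most $A$ fill a finite volume, of exact order $A^{(g-1)\dim G}$ for large $A$. The area action therefore gives finite volumes at every positive coupling. For a second action, obtained by integrating over complex structures, we find the volumes in closed form: they are Mirzakhani's volumes times an explicit product over the degrees of $G$. We also show that the moduli space of quasi-Fuchsian groups has finite Goldman volume with no regularization.
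\end{abstract}

\maketitle

\section{Introduction}

Mirzakhani's computation of Weil--Petersson volumes \cite{Mir} has become a basic tool in random hyperbolic geometry and in two-dimensional gravity. One would like to have these volumes in higher Teichm\"uller theory (due to Hitchin \cite{Hi92}, Labourie \cite{La06}, Fock and Goncharov \cite{FG}), where $PSL_2(\R)$ is replaced by a split group $G$. Much of what is needed is available: a symplectic form, a proper action of the mapping-class group, and the McShane identities of Labourie and McShane \cite{LM} and of Huang and Sun \cite{HS}. The volumes themselves, however, are infinite as soon as the rank $r$ of $G$ exceeds one, as was proved by Choi and Jung \cite{CJ}. A simple closed curve carries $r$ twist flows, and the Dehn twist closes up only one direction among them.

This leaves the problem of finding a geometric, mapping-class-invariant cutoff or weight that makes the volume finite. For $G=PSL_3(\R)$, Sun \cite{Sun} proved finiteness, with a polynomial upper bound, for convex projective structures whose projective invariants are bounded, and deduced finiteness for those of bounded area. We know of no such result for general $G$. Nor do we know of a growth exponent, or a closed formula, for any $G$ of rank at least two. Here we obtain all three, for closed surfaces and every split simple group.

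We take the idea of a regularizing action from Chekhov \cite{Ch}, who met the same obstacle in rank one. Bordered cusps add noncompact directions that the modular group does not see, and he suppresses them by a weight $e^{-S}$. His action is assembled from quantities depending on an auxiliary \emph{decoration} by horocycles, but is itself independent of it. (Goncharov and Sun \cite{GS} use an action that retains the decoration.) Chekhov integrates against a Duistermaat--Heckman volume form, and in the continuum limit finds the Schwarzian, which generates a circle action and is exactly integrable for that reason \cite{SW}.

We use no theorem of \cite{Ch}, but our construction resembles his. Our decoration is a complex structure on the surface. The decorated quantity is the energy of a harmonic map, which again generates a circle action. The work consists in removing the decoration without losing control of the volume.

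\subsection{The Goldman form on Hitchin components}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\Gamma$, mapping-class group $\Mod$, and Teichm\"uller space $\fT$. Let $G$ be the connected adjoint group of a split real simple Lie algebra $\mathfrak g$ of rank $r$, and let $d_1=2,d_2,\dots,d_r$ be the degrees of its basic invariant polynomials. We set
$$
n_i=(2d_i-1)(g-1),\qquad n=\sum_{i=1}^r n_i=(g-1)\dim G .
$$
Let $\iota:PSL_2(\R)\to G$ be the principal embedding and $j_X$ the Fuchsian holonomy of $X\in\fT$. We let $\cR$ denote the connected component of $\operatorname{Hom}(\Gamma,G)$ containing the representations $\iota\circ j_X$. The \emph{Hitchin component} $\cH=\cR/G$ is a cell of dimension $2n$ \cite{Hi92}, on which $\Mod$ acts properly discontinuously \cite{La08,GW}.

Let $B$ be the multiple of the Killing form for which the totally geodesic plane determined by $\iota$ in the symmetric space $G/K$ has curvature $-1$. The Goldman symplectic form \cite{Go84} and its volume are
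$$
\omega(\alpha,\alpha')=\int_\Sigma B(\alpha\wedge\alpha'),\qquad d\Omega=\frac{|\omega^n|}{n!}.
$$
Both are $\Mod$-invariant. We write $\Vol$ for volumes measured with $d\Omega$.

Quotients are always understood as orbifolds. If $\Mod$ acts properly discontinuously on a manifold $\cU$ with an invariant measure, we choose a continuous $\chi\ge0$ with $\sum_{\phi\in\Mod}\chi(\phi x)=1$ for all $x$. For invariant $F\ge0$ we put $\int_{\cU/\Mod}F:=\int_{\cU}\chi F$, which does not depend on $\chi$.

\subsection{Harmonic maps and the circle action}

For $X\in\fT$ and a representation $\rho$, let
$$
E(X,\rho)=\inf_f\ \frac12\int_X|df|^2 ,
$$
where $f:\widetilde\Sigma\to G/K$ runs over locally Lipschitz $\rho$-equivariant maps. Clearly $E(\phi X,\phi\rho)=E(X,\rho)$ for $\phi\in\Mod$. For $\rho\in\cR$, the infimum is attained by a unique harmonic map \cite{Cor}, which depends smoothly on $(X,\rho)$. This map splits the flat connection as $\nabla+\psi$, with $\nabla$ a $K$-connection. The $(1,0)$-part $\Phi$ of $\psi$ is the Higgs field. We need two theorems of Hitchin.

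\begin{itemize}
\item[(H1)] \cite{Hi87} For fixed $X$, the rotation $\psi\mapsto\psi\cos\theta+{*\psi}\sin\theta$ defines a circle action on $\cH$. It multiplies $\Phi$ by $e^{-i\theta}$, and its Hamiltonian is $E(X,\cdot)$, up to sign.
\item[(H2)] \cite{Hi92} Evaluating the basic invariant polynomials on $\Phi$ gives a diffeomorphism $\cH\to\bigoplus_{i=1}^rH^0(X,K_X^{d_i})$, which sends $\iota\circ j_X$ to the origin.
\end{itemize}

\subsection{The soap film}

The main object of this paper is the decoration-independent function
\begin{equation}\label{area}
\cA(\rho)=\inf_{X\in\fT}E(X,\rho).
\end{equation}
Energy dominates area, with equality for conformal maps. Labourie \cite{La08} proved that the infimum is attained, by a minimal surface. Thus $\cA(\rho)$ is the area of the smallest equivariant soap film in $G/K$. Minimal surfaces need not be unique in rank at least three \cite{SS}, so they cannot serve as coordinates on $\cH$.

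For $G=PSL_2(\R)$, the function $\cA$ is constant and equals
$$
E_0:=4\pi(g-1).
$$
The action $S=\kappa\cA$, with a coupling constant $\kappa>0$, therefore changes the classical volumes only by the factor $e^{-\kappa E_0}$.

\subsection{Main results and plan of the paper}

In Sec.~\ref{s:action}, we study the volumes
$$
N(A)=\Vol\bigl(\{\rho\in\cH:\cA(\rho)\le A\}/\Mod\bigr),\qquad
V^{\rm area}_{g,G}(\kappa)=\int_{\cH/\Mod}e^{-\kappa\cA}\,d\Omega .
$$
Theorem~\ref{th:finite} states that they are finite for all $G$, $A$, and $\kappa>0$. We then remove the decoration by integration instead of minimization, and in Theorem~\ref{th:exact} we evaluate the resulting volumes:
$$
V^{\rm int}_{g,G}(\kappa)=V_g^{\rm Mir}\prod_{i=2}^r\Bigl(\frac{2\pi}{\kappa d_i}\Bigr)^{(2d_i-1)(g-1)} .
$$
Here $V_g^{\rm Mir}$ is the Weil--Petersson volume of the moduli space of curves.

In Sec.~\ref{s:large}, we combine bending with total positivity to prove a lower bound. The outcome, Theorem~\ref{th:sharp}, is that $N(A)$ has exact order $A^{(g-1)\dim G}$ whenever $r\ge2$.

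In Sec.~\ref{s:QF}, we apply the method to quasi-Fuchsian groups. There the action is bounded, so the unweighted volume is finite (Theorem~\ref{th:QF}).

We list open questions in the conclusion. Appendix~A contains a standard comparison of the energy with the size of generators, and Appendix~B fixes the normalization in (H1).

\section{The action on a Hitchin component}\label{s:action}

\subsection{Deriving the action}

We first record how the energy reacts to a change of decoration. Let $d_T$ be the Teichm\"uller distance, normalized so that the extremal dilatation is $e^{2d_T}$.

\begin{lemma}\label{lm:qc}
For every $\rho$ and all $X,X'\in\fT$,
$$
E(X',\rho)\le e^{2d_T(X,X')}E(X,\rho).
$$
\end{lemma}

\begin{proof}
Let $h:X'\to X$ be the Teichm\"uller map, which is Lipschitz, and let $Q$ be its dilatation. Almost everywhere,
$$
|d(f\circ h)|^2\le Q\,(|df|^2\circ h)\operatorname{Jac}h .
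$$
Integrate and take the infimum over $f$.
\end{proof}

With the decoration fixed, the distribution of the energy can be found exactly. Localization on Higgs moduli spaces goes back to Moore, Nekrasov, and Shatashvili \cite{MNS}, and the next lemma is its simplest instance. What matters for us is that the answer is the same for all $X$, however close to the boundary of moduli space.

\begin{lemma}\label{lm:DH}
For every $X\in\fT$ and $A\ge E_0$,
\begin{equation}\label{DH}
\Vol\{\rho\in\cH:E(X,\rho)\le A\}=\frac{(2\pi)^n(A-E_0)^n}{n!\,\prod_{i=1}^rd_i^{n_i}} .
\end{equation}
For $A<E_0$ this set is empty.
\end{lemma}

\begin{proof}
In the coordinates (H2), the circle acts linearly. Up to a common sign, it has weight $d_i$ on the $i$th summand, whose complex dimension is $n_i$ by the Riemann--Roch theorem. The only fixed point is therefore $\iota\circ j_X$. Its harmonic map is an isometric embedding of the hyperbolic plane, so its energy is $E_0$.

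By (H1), this is the only critical point of $E(X,\cdot)$. This function is nonnegative, and it is proper by Lemma~\ref{lm:size}(a), so the critical point is the global minimum. The equivariant Darboux theorem provides local coordinates $z\in\C^n$, with the standard symplectic form, in which
$$
E=E_0+\frac12\sum_{k=1}^nw_k|z_k|^2 .
$$
The $w_k$ are positive because we are at a minimum. They are the numbers $d_i$, each repeated $n_i$ times.

For $A$ close to $E_0$, the sublevel set lies in this chart by properness. It is an ellipsoid, whose volume is given by (\ref{DH}). The Duistermaat--Heckman theorem \cite{DH} states that the push-forward of the Liouville measure under a proper Hamiltonian of a circle action has polynomial density on each interval of regular values. All of $(E_0,\infty)$ is such an interval, so (\ref{DH}) holds throughout.
\end{proof}

\subsection{Volumes of moduli spaces}

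The next two lemmas will also be used in Sec.~\ref{s:QF}. In them, $\cU$ is a $\Mod$-invariant open subset of the smooth part of a character variety, on which $\Mod$ acts properly discontinuously.

\begin{lemma}\label{lm:exchange}
Let $\nu$ be a locally finite $\Mod$-invariant measure on $\fT$. Let $F\ge0$ be a measurable function on $\fT\times\cU$, invariant under the diagonal action. Then
$$
\int_{\cU/\Mod}d\Omega(\rho)\int_{\fT}F(X,\rho)\,d\nu(X)=\int_{\fT/\Mod}d\nu(X)\int_{\cU}F(X,\rho)\,d\Omega(\rho).
$$
\end{lemma}

\begin{proof}
The left side equals
$$
\sum_\phi\iint\chi_{\cU}(\rho)\,\chi_{\fT}(\phi X)\,F(X,\rho)\,d\nu\,d\Omega .
$$
In the term indexed by $\phi$, substitute $(\phi^{-1}X,\phi^{-1}\rho)$ for $(X,\rho)$. Then sum $\chi_{\cU}(\phi^{-1}\rho)$ over $\phi$.
\end{proof}

We want to apply this with a measure $\nu$ that gives definite mass to every ball on which Lemma~\ref{lm:qc} controls the energy. The Weil--Petersson measure does not, since it gives small mass to Teichm\"uller balls in the thin part.

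Instead we use a theorem of McMullen \cite[Theorem~1.1]{Mc}. There is an invariant K\"ahler metric on $\fT$ that is bi-Lipschitz to the Teichm\"uller metric, has bounded sectional curvature and injectivity radius bounded below, and gives finite volume to $\fT/\Mod$. For its Riemannian measure $\nu$, volume comparison yields a constant $b_g>0$ such that
\begin{equation}\label{balls}
\nu\{X':d_T(X,X')\le1\}\ge b_g\qquad\text{for all }X\in\fT .
\end{equation}
Put $C_g=\nu(\fT/\Mod)/b_g<\infty$.

\begin{lemma}\label{lm:average}
Suppose that $\Vol\{\rho\in\cU:E(X,\rho)\le A\}\le u(A)$ for all $X\in\fT$ and $A>0$. Then
$$
\Vol\bigl(\{\rho\in\cU:\cA(\rho)\le A\}/\Mod\bigr)\le C_g\,u(15A).
$$
\end{lemma}

\begin{proof}
If $\cA(\rho)\le A$, then $E(X,\rho)\le2A$ for some $X$. By Lemma~\ref{lm:qc}, we have $E(\cdot,\rho)\le2e^2A\le15A$ on the unit ball around $X$.

Apply Lemma~\ref{lm:exchange} to the indicator function of $\{E\le15A\}$. By (\ref{balls}), the left side is at least $b_g$ times the volume in question. The right side is at most $\nu(\fT/\Mod)\,u(15A)$.
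\end{proof}

Take $\cU=\cH$ and use Lemma~\ref{lm:DH}. Since $V^{\rm area}_{g,G}(\kappa)=\kappa\int_0^\infty e^{-\kappa A}N(A)\,dA$, we arrive at the following theorem.

\begin{theorem}\label{th:finite}
For every split real simple group $G$ and all $A,\kappa>0$,
$$
N(A)\le C_g\,\frac{(30\pi A)^n}{n!\,\prod_{i=1}^rd_i^{n_i}},\qquad
V^{\rm area}_{g,G}(\kappa)\le C_g\prod_{i=1}^r\Bigl(\frac{30\pi}{\kappa d_i}\Bigr)^{n_i}.
$$
The constant $C_g$ depends only on the genus. In particular, all these volumes are finite.
\end{theorem}

\subsection{Mirzakhani volumes and the integrated action}

The decoration can also be integrated out, as one passes from the Nambu--Goto action to Polyakov's. Let $dX$ be the Weil--Petersson measure, and define a $\Mod$-invariant action on $\cH$ by
\begin{equation}\label{Sint}
e^{-S_\kappa(\rho)}=\Bigl(\frac\kappa\pi\Bigr)^{3g-3}\int_{\fT}e^{-\kappa(E(X,\rho)-E_0)}\,dX .
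\end{equation}
By Lemma~\ref{lm:DH}, for every $X$ we have
$$
\int_{\cH}e^{-\kappa(E(X,\rho)-E_0)}\,d\Omega(\rho)=\prod_{i=1}^r\Bigl(\frac{2\pi}{\kappa d_i}\Bigr)^{n_i}.
$$
The factor with $i=1$ is $(\pi/\kappa)^{3g-3}$, and it cancels the prefactor in (\ref{Sint}). Lemma~\ref{lm:exchange} with $d\nu=dX$ now gives the volumes.

\begin{theorem}\label{th:exact}
For every split real simple group $G$ and every $\kappa>0$,
$$
V^{\rm int}_{g,G}(\kappa):=\int_{\cH/\Mod}e^{-S_\kappa}\,d\Omega
=V_g^{\rm Mir}\prod_{i=2}^r\Bigl(\frac{2\pi}{\kappa d_i}\Bigr)^{(2d_i-1)(g-1)} .
$$
\end{theorem}

\begin{remark}
After normalization, $e^{-\kappa E}\,dX\,d\Omega$ is a probability measure on $(\fT\times\cH)/\Mod$, and so defines a random Hitchin representation. By the same two lemmas, $X$ is a Weil--Petersson random surface, and $\kappa(E-E_0)$ is independent of $X$ and has the gamma distribution with shape parameter $n$.
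\end{remark}

\subsection{Examples}

For $G=PSL_2(\R)$ the product is empty, and we recover $V_g^{\rm Mir}$ for every $\kappa$. The groups of rank two have $d_2=3,4,6$, so
\begin{align*}
V^{\rm int}_{g,PSL_3}&=V_g^{\rm Mir}\Bigl(\frac{2\pi}{3\kappa}\Bigr)^{5g-5},\\
V^{\rm int}_{g,PSp_4}&=V_g^{\rm Mir}\Bigl(\frac{\pi}{2\kappa}\Bigr)^{7g-7},\\
V^{\rm int}_{g,G_2}&=V_g^{\rm Mir}\Bigl(\frac{\pi}{3\kappa}\Bigr)^{11g-11}.
\end{align*}
Since $V_2^{\rm Mir}=43\pi^6/2160$, the regularized volume of the moduli space of convex projective surfaces of genus two is $86\pi^{11}/(32805\,\kappa^5)$.

\section{The volumes in the limit of large area}\label{s:large}

We now assume $r\ge2$ and prove that the exponent in Theorem~\ref{th:finite} is exact. The set $\{E(X,\cdot)\le A\}$ has volume of order $A^n$, but it may overlap many of its $\Mod$-translates. We move it by a symplectomorphism to a position where the number of overlaps is bounded. Choi and Jung \cite{CJ} also use Goldman flows to separate sets in the quotient, and positivity estimates for lengths of curves appear in the work of Zhang \cite{Zh}.

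Fix $X\in\fT$ and use it to identify $\widetilde\Sigma$ with the hyperbolic plane. The constants $C$ and $c$ are positive and may change from line to line. They depend on $G$, $X$, and the choices fixed below, but not on representations, curves, or scale parameters.

\subsection{Total positivity}

Fix a pinning of $G$ compatible with $\iota$. Let $\mathfrak a$ be the split Cartan subalgebra, $M$ its finite centralizer in $K$, and $U^\pm$ the maximal unipotent subgroups. Let $G_{>0}=U^-_{>0}\exp(\mathfrak a)\,U^+_{>0}$ be the totally positive semigroup. For $s\in\Gamma\setminus\{1\}$, let $l_s$ be the oriented axis of $s$. We use the following published results.

\begin{itemize}
\item[(P1)] (Lusztig \cite[\S\S3, 5, 8]{Lu}.) There is a faithful representation $G\subset SL(\mathbb V)$, with a basis of weight vectors, in which all matrix entries of every element of $G_{>0}$ are positive. For simply laced $G$, take the adjoint representation with its canonical basis. In general, take that of a simply laced group of which $G$ is a folding. Moreover, $\iota$ sends $2\times2$ matrices with positive entries into $G_{>0}$.
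\item[(P2)] (Labourie \cite{La06}; Fock and Goncharov \cite{FG}.) For $\rho\in\cR$ and $s\ne1$, there is $h_s\in G$ with $h_s^{-1}\rho(s)h_s\in M\exp\lambda_s$, where $\lambda_s$ lies in the open positive chamber of $\mathfrak a$. Cyclically ordered endpoints of axes correspond to positive configurations of attracting and repelling flags.
\end{itemize}

The element $h_s$ is unique up to right multiplication by $M\exp\mathfrak a$. We require $h_s\in KU^+$, which makes it unique up to $M$. The group $M$ acts on $\mathbb V$ by diagonal matrices of signs.

Let $\|\rho\|$ be the largest operator norm on $\mathbb V$ of the images of a fixed finite symmetric generating set of $\Gamma$. For $x\in G$, let $L(x)$ be the logarithm of its spectral radius on $\mathbb V$. The weights $\mu_\beta$ of the basis vectors span $\mathfrak a^*$ and sum to zero, so
\begin{equation}\label{weights}
c\|w\|\le\max_\beta\mu_\beta(w)\le C\|w\|\qquad(w\in\mathfrak a).
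\end{equation}

Call an ordered pair of oriented geodesics \emph{nested} if they are disjoint, have no common endpoint, and the half-plane to the right of the second is contained in the half-plane to the right of the first.

\begin{lemma}\label{lm:entries}
Fix $s,s',\gamma\in\Gamma$ such that $(l_s,\gamma l_{s'})$ is nested, and put $T=h_s^{-1}\rho(\gamma)h_{s'}$. No entry of $T$ vanishes, for any $\rho\in\cR$. If $\|\rho\|\le e^\tau$ with $\tau\ge1$, then every entry of $T$ has absolute value at least $e^{-C\tau}$, and $\|h_s^{\pm1}\|\le e^{C\tau}$.
\end{lemma}

\begin{proof}
Conjugate so that the attracting and repelling flags of $\rho(s)$ are the standard flags $F^+$ and $F^-$. By (P2), after a further conjugation by a diagonal matrix, the flags of $\rho(\gamma s'\gamma^{-1})$ are $uF^+$ and $uu'F^+$, with $u,u'\in U^-_{>0}$.

We have $u'F^+=u''F^-$ for some $u''\in U^+_{>0}$ \cite[Theorem~8.7]{Lu}. Hence $uu''\in G_{>0}$ carries the first pair of flags to the second. It follows that $T$ differs from $uu''$ by invertible diagonal factors on the left and on the right. By (P1), its entries are nonzero.

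The reciprocals of their absolute values are thus continuous semialgebraic functions on the closed semialgebraic set $\cR$. So are the norms of $h_s^{\pm1}$, taken in the Euclidean structure of the basis. Every such function is bounded by a constant times a power of $\|\rho\|$ \cite[Proposition~2.6.2]{BCR}.
\end{proof}

\subsection{Bending along a pants decomposition}

Fix $v\in\mathfrak a$ on which one simple root is positive and another is negative. This is the place where we need $r\ge2$. The vector $v^*=-w_0v$, where $w_0$ is the longest Weyl group element, has the same property. Neither vector lies in the closed positive chamber or in its negative. By compactness, for $w\in\{v,v^*\}$, $R\ge0$, $k\in\mathbb Z$, and $\lambda$ in the positive chamber,
\begin{equation}\label{cone}
\|Rw+k\lambda\|\ge c\,(R+|k|\,\|\lambda\|).
\end{equation}

Let $\cP$ be a geodesic pants decomposition, with curves represented by $a_1,\dots,a_{3g-3}\in\Gamma$. Put $v_s=v$ for $s=a_i$ and $v_s=v^*$ for $s=a_i^{-1}$. Then $\xi_s:=\Ad(h_s)v_s$ satisfies $\xi_{s^{-1}}=-\xi_s$. Every oriented lift of a curve of $\cP$ has the form $l=\delta l_s$, with $\delta\in\Gamma$ and $s$ among the $a_i^{\pm1}$. We set $\xi_l=\Ad(\rho(\delta))\xi_s$.

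Choose a base point $x_0$ off the lifts. For $\gamma\in\Gamma$, let $l_1,\dots,l_p$ be the lifts crossed by the segment from $x_0$ to $\gamma x_0$, in order, each oriented so that it is crossed from left to right. The \emph{bent} representation is
\begin{equation}\label{bend}
\rho^R(\gamma)=e^{R\xi_{l_1}}\cdots e^{R\xi_{l_p}}\rho(\gamma).
\end{equation}
Its conjugacy class does not depend on $x_0$. By Goldman's theorem on twist flows \cite{Go86}, $R\mapsto\rho^R$ is, up to the direction of time, the Hamiltonian flow of $\sum_iB(v,\lambda_{a_i})$. Bending is therefore a volume-preserving diffeomorphism of $\cH$.

We need a normal form for an oriented simple closed geodesic $b$ not in $\cP$. It crosses $\cP$ some number $p\ge1$ of times. Let $l_j$, $j\in\mathbb Z$, be the successive lifts crossed by its axis, oriented as above. Each pair $(l_{j-1},l_j)$ is nested and is determined, modulo $\Gamma$, by a simple arc in a pair of pants. There are finitely many homotopy classes of such arcs. We can therefore fix, independently of $b$, a finite list of pairs $(l_s,\gamma l_{s'})$ representing all the $\Gamma$-orbits that occur.

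The stabilizer of $l_s$ is generated by $s$. Moving each successive pair to its representative, we find that $b$ is conjugate to
\begin{equation}\label{word}
\gamma_1s_1^{k_1}\gamma_2s_2^{k_2}\cdots\gamma_ps_p^{k_p},\qquad k_j\in\mathbb Z .
\end{equation}
Here $s_0=s_p$, every pair $(l_{s_{j-1}},\gamma_jl_{s_j})$ is on the list, and the axis of this word crosses the lifts
$$
l_j=\gamma_1s_1^{k_1}\cdots\gamma_{j-1}s_{j-1}^{k_{j-1}}\gamma_j\,l_{s_j}.
$$
Only finitely many curves satisfy a given bound on $p+\sum_j|k_j|$.

\begin{lemma}\label{lm:bend}
There are constants $C_1,C_2\ge1$ and $c>0$ with the following property. Let $\rho\in\cR$ and $\tau\ge1$ satisfy $\|\rho\|\le e^\tau$, and put $R=C_1\tau$. Then $\|\rho^R\|\le e^{C_2\tau}$, and every simple closed curve $b\notin\cP$, written as in (\ref{word}), satisfies
$$
L(\rho^R(b))\ge c\sum_{j=1}^p\bigl(\tau+|k_j|\,\|\lambda_{s_j}\|\bigr).
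$$
Here the vectors $\lambda_{s_j}$ are those of $\rho$.
\end{lemma}

\begin{proof}
Put $T_j=h_{s_{j-1}}^{-1}\rho(\gamma_j)h_{s_j}$ and $D_j=h_{s_j}^{-1}\rho(s_j)h_{s_j}$. The matrices $D_j$ are diagonal. Applying (\ref{bend}) with a base point on the axis of (\ref{word}), we see that $\rho^R(b)$ is conjugate to $\prod_{j=1}^pT_jD_j^{k_j}e^{Rv_{s_j}}$. Consequently
\begin{equation}\label{trace}
\tr\rho^R(b)=\sum_{\beta_1,\dots,\beta_p}\ \prod_{j=1}^p(T_j)_{\beta_{j-1}\beta_j}\,(D_j)_{\beta_j\beta_j}^{k_j}\,e^{R\mu_{\beta_j}(v_{s_j})},
\qquad\beta_0=\beta_p .
\end{equation}

We claim that every summand is positive. A summand does not change when the $h_s$ are multiplied on the right by diagonal matrices. It is therefore a well-defined continuous function on the connected set $\cR$, and it never vanishes by Lemma~\ref{lm:entries}. It suffices to find its sign at $\rho=\iota\circ j_X$.

At this point we may take $h_s=\iota(y_s)$, where $y_s\in PSL_2(\R)$ carries the oriented geodesic from $0$ to $\infty$ onto $l_s$. By nestedness, $y_{s_{j-1}}^{-1}j_X(\gamma_j)y_{s_j}$ maps the interval $[0,\infty]$ into its interior. It is thus represented by a matrix with positive entries, and $T_j$ has positive entries by (P1). The diagonal entries of $D_j$ are positive as well. The claim follows.

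The trace is therefore at least as large as any one summand. For each $j$, choose $\beta_j$ to maximize $\mu_\beta(Rv_{s_j}+k_j\lambda_{s_j})$. Lemma~\ref{lm:entries} applies with one constant to the whole finite list of pairs. Together with (\ref{weights}) and (\ref{cone}), it gives
$$
L(\rho^R(b))+\log\dim\mathbb V\ \ge\ \log\tr\rho^R(b)\ \ge\ \sum_{j=1}^p\bigl(cR+c|k_j|\,\|\lambda_{s_j}\|-C\tau\bigr).
$$
The constants here do not depend on $R$. Since $p\ge1$ and $\tau\ge1$, the required inequality follows for $R=C_1\tau$ once $C_1$ is large enough.

Finally, for each generator, (\ref{bend}) is a product of a fixed number of factors. By Lemma~\ref{lm:entries}, each has norm at most $e^{C(\tau+R)}$. This gives $C_2$.
\end{proof}

\subsection{The growth exponent}

\begin{theorem}\label{th:sharp}
Let $G$ be a split real simple group of rank at least two. There are positive constants $c$ and $C$, depending on $G$ and $g$, such that for all sufficiently large $A$ and all sufficiently small $\kappa>0$,
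\begin{gather*}
c\,A^{(g-1)\dim G}\le N(A)\le C\,A^{(g-1)\dim G},\\
c\,\kappa^{-(g-1)\dim G}\le V^{\rm area}_{g,G}(\kappa)\le C\,\kappa^{-(g-1)\dim G}.
\end{gather*}
\end{theorem}

\begin{proof}
The upper bounds are contained in Theorem~\ref{th:finite}. As $V^{\rm area}_{g,G}(\kappa)\ge e^{-1}N(1/\kappa)$, we only have to bound $N(A)$ from below.

Fix two pants decompositions $\cP'$ and $\cP$ with no curve in common. Let $t^2\ge2E_0$. By Lemma~\ref{lm:DH}, the set $\{E(X,\cdot)\le t^2\}$ has volume at least $ct^{2n}$. By Lemma~\ref{lm:size}(a), each of its points has a representative $\rho$ with $\|\rho\|\le e^{Ct}$. We bend this set twice.

{\bf Step 1.} Apply Lemma~\ref{lm:bend} to $\cP'$, with $\tau$ a fixed multiple of $t$. We obtain $\rho_1$ with $\|\rho_1\|\le e^{Ct}$ and $L(\rho_1(a_i))\ge ct$ for every curve $a_i$ of $\cP$. By (\ref{weights}), the vectors $\lambda_s$ of $\rho_1$ have norm at least $ct$ for all $s=a_i^{\pm1}$.

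{\bf Step 2.} Apply Lemma~\ref{lm:bend} to $\rho_1$ and $\cP$, with $\tau$ a larger fixed multiple of $t$. We obtain $\rho_2$ such that
\begin{equation}\label{final}
\|\rho_2\|\le e^{Ct},\qquad L(\rho_2(b))\ge ct\Bigl(p+\sum_j|k_j|\Bigr)
\end{equation}
for every simple closed curve $b\notin\cP$.

Both bending times depend only on $t$. Hence the classes of the $\rho_2$ form a set $W_t\subset\cH$ of volume at least $ct^{2n}$. By Lemma~\ref{lm:size}(b), we have $\cA\le Ct^2$ on $W_t$.

{\bf Step 3.} Fix a finite system of oriented simple closed curves that fills $\Sigma$. Suppose that both $\rho$ and $\phi\rho$ belong to $W_t$, where $\phi\in\Mod$. For $b$ in the system, the first inequality in (\ref{final}), applied to $\phi\rho$, gives
$$
L\bigl(\rho(\phi^{-1}b)\bigr)=L\bigl((\phi\rho)(b)\bigr)\le Ct .
$$
By the second inequality, applied to $\rho$, the curve $\phi^{-1}b$ either lies in $\cP$ or has $p+\sum_j|k_j|$ bounded independently of $t$. So it belongs to a fixed finite set of curves.

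A filling system has finite stabilizer in $\Mod$. Hence $\phi$ belongs to a finite set $\Lambda$ that does not depend on $t$ or $\rho$. It follows that $\sum_\phi\mathbf 1_{W_t}(\phi\rho)\le|\Lambda|$ for every $\rho\in\cH$. This sum vanishes unless $\cA(\rho)\le Ct^2$, so
$$
ct^{2n}\le\Vol(W_t)=\int_{\cH}\chi(\rho)\sum_\phi\mathbf 1_{W_t}(\phi\rho)\,d\Omega\le|\Lambda|\,N(Ct^2).
$$
Setting $A=Ct^2$ completes the proof.
\end{proof}

\subsection{Comparison with existing results}

Letting $A\to\infty$ in Theorem~\ref{th:sharp} recovers the theorem of Choi and Jung \cite{CJ} for Hitchin components, and supplies the rate of divergence.

For $G=PSL_3(\R)$, points of $\cH$ are convex projective structures, and Sun's cutoff \cite{Sun} can be expressed through the Hilbert area. In this case the equivariant minimal surface is unique and comes from the hyperbolic affine sphere \cite{La07,Lof}. Its induced metric lies between two universal multiples of the Blaschke metric, because the Pick tensor of such a sphere has universally bounded norm. The Blaschke and Hilbert metrics are in turn uniformly bi-Lipschitz \cite{BH}. Thus $\cA$ is comparable to the Hilbert area, and we obtain the exact exponent in the closed case.

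\begin{corollary}
The unmarked convex projective structures of Hilbert area at most $A$ on a closed surface of genus $g$ have Goldman volume between $cA^{8g-8}$ and $CA^{8g-8}$, for all sufficiently large $A$.
\end{corollary}

Sun's method, which rests on McShane identities, handles surfaces with prescribed boundary lengths. We do not treat that case.

\section{The volume of the moduli space of quasi-Fuchsian groups}\label{s:QF}

Let $\cX$ be the character variety of $\Gamma$ in $SL_2(\C)$, and $\cX^\circ$ its smooth open subset of irreducible representations. We take $B(x,y)=2\operatorname{Re}\tr(xy)$. The symmetric space is then hyperbolic three-space, and $\omega$ is the real part of the holomorphic Goldman form. Harmonic maps exist, and (H1) holds on $\cX^\circ$ \cite{Cor,Hi87}.

Since $\cX$ is singular, we replace localization by a symmetry argument. It uses two further results.

\begin{itemize}
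\item[(Q1)] (Bellamy and Schedler \cite{BS}.) The variety $\cX$ has symplectic singularities: the holomorphic Goldman form extends to a regular two-form on any resolution. A resolution is a proper map, so every compact subset of $\cX$ meets $\cX^\circ$ in a set of finite volume.
\item[(Q2)] (The first variation of energy; see \cite{We}.) Along a smooth path $X_s$ in $\fT$ with Beltrami differentials $\eta_s$, the derivative $\partial_sE(X_s,\rho)$ is a universal multiple of $\operatorname{Re}\int\eta_s\,q$. Here $q$ is the Hopf differential of the harmonic map, which is quadratic in $\Phi$.
\end{itemize}

\begin{lemma}\label{lm:constant}
The volume $u(A)=\Vol\{\rho\in\cX^\circ:E(X,\rho)\le A\}$ is finite and does not depend on $X$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:size}(a), the set is relatively compact in $\cX$. Its volume is then finite by (Q1).

Let $F$ be a compactly supported $C^1$ function on $\R$, let $X_s$, $0\le s\le1$, be a smooth path, and put
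$$
I(s)=\int_{\cX^\circ}F(E(X_s,\rho))\,d\Omega .
$$
By Lemma~\ref{lm:qc}, we have $|\partial_sE|\le CE$, and the integrand vanishes outside a fixed set of finite volume. We may therefore differentiate under the integral sign:
$$
I'(s)=\int_{\cX^\circ}F'(E)\,\partial_sE\,d\Omega .
$$
Rotate through $\theta=\pi/2$, using the circle action of $X_s$. This preserves $d\Omega$ and $E$, and it sends $q$ to $-q$. By (Q2), the integrand changes sign, so $I'(s)=0$. The push-forward of $d\Omega$ under $E(X,\cdot)$ is thus independent of $X$.
\end{proof}

Let $\mathcal{QF}$ be the space of marked quasi-Fuchsian groups in $PSL_2(\C)$. By Bers's simultaneous uniformization, $\Mod$ acts on it properly discontinuously. Its preimage $\cU\subset\cX^\circ$ is an equivariant covering of degree $2^{2g}$.

For $\rho\in\cU$, a boundary component of the convex core is a pleated surface \cite{EM}. It provides a hyperbolic structure $X$ and a $1$-Lipschitz equivariant map, so that $\cA(\rho)\le E(X,\rho)\le E_0$. The action is therefore bounded on all of $\cU$, and Lemmas~\ref{lm:average} and~\ref{lm:constant} give the following theorem.

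\begin{theorem}\label{th:QF}
The moduli space of quasi-Fuchsian groups of genus $g\ge2$ has finite Goldman volume:
$$
\Vol(\mathcal{QF}/\Mod)\le2^{-2g}\,C_g\,u(15E_0)<\infty .
$$
\end{theorem}

\section{Concluding remarks}

We end with questions that the paper leaves open.

\begin{itemize}
\item The constants in Theorem~\ref{th:sharp} do not match. Does $N(A)/A^{(g-1)\dim G}$ converge? A limit would be a higher-rank analogue of the integral over moduli space of the Thurston volume of the unit ball.
\item The closed formula concerns the integrated action, and we have none for $V^{\rm area}_{g,G}$. In rank two, $\cH$ is a vector bundle over $\fT$. Localization to the zero section suggests an answer in terms of Chern classes of the bundle of $d_2$-differentials, but we have not controlled the boundary terms.
\item The rotation in (H1) does not preserve prescribed hyperbolic boundary monodromy. Surfaces with holes or crowns therefore need a further idea. It would be interesting to combine the area with the boundary action of \cite{Ch}.
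\item Lemma~\ref{lm:average} applies to any domain of discontinuity, for instance to maximal or Anosov representations. To obtain polynomial growth there, one needs a version of Lemma~\ref{lm:DH} on singular moduli spaces.
\item The probability measure of Sec.~\ref{s:action} makes it possible to ask about the entropy, the systole, and the limit cone of a random Hitchin representation of large genus.
\end{itemize}

\appendix

\section{Energy and the size of generators}

The following comparison is standard. It applies both to $\cR$ and to irreducible representations in $SL_2(\C)$.

\begin{lemma}\label{lm:size}
Fix $X\in\fT$. There is a constant $C$ such that the following hold for all $t\ge1$.
\begin{itemize}
\item[(a)] If $E(X,\rho)\le t^2$, then $\rho$ has a conjugate with $\|\rho\|\le e^{Ct}$.
\item[(b)] If $\|\rho\|\le e^t$, then $E(X,\rho)\le Ct^2$.
\end{itemize}
\end{lemma}

\begin{proof}
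Let $o$ be the base point of $G/K$. By the Cartan decomposition, the quantities $1+d(o,xo)$ and $1+\log\|x\|$ are comparable for $x\in G$.

(a) The target has nonpositive curvature. The Bochner formula for the harmonic map $f$ therefore gives $\Delta|df|^2\ge-C|df|^2$ on the compact surface $X$. By the mean-value inequality, $\sup|df|^2\le CE(X,\rho)$, so $f$ is $Ct$-Lipschitz. Conjugate $\rho$ so that $f(x_0)=o$. Each generator then moves $o$ by at most $Ct$.

(b) Fix a triangulation of $\Sigma$ with a single vertex, and let $x_0$ be a lift of this vertex. Send $\gamma x_0$ to $\rho(\gamma)o$. Extend equivariantly over edges by geodesic segments of constant speed, and over triangles by geodesic coning from a vertex. All image edges have length at most $Ct$. The distance function of $G/K$ is convex, so the resulting map is $Ct$-Lipschitz and has energy at most $Ct^2$.
\end{proof}

\section{The energy as a Hamiltonian}

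We repeat Hitchin's computation, since Theorem~\ref{th:exact} depends on its normalization. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The $\mathfrak p$-valued form $\psi$ is identified, up to sign, with $df$, so
$$
E=\frac12\int_\Sigma B(\psi\wedge{*\psi}).
$$
Flatness and harmonicity read
$$
F_\nabla+\tfrac12[\psi\wedge\psi]=0,\qquad d_\nabla\psi=0,\qquad d_\nabla{*\psi}=0 .
$$
We have $[{*\psi}\wedge{*\psi}]=[\psi\wedge\psi]$ and $[\psi\wedge{*\psi}]=0$, so the rotation in (H1) preserves these equations. It has period $2\pi$ and generator $(0,{*\psi})$.

Let $(\dot\nabla,\dot\psi)$ be tangent to a family of solutions. Since $B(\mathfrak k,\mathfrak p)=0$,
$$
\omega\bigl((0,{*\psi}),(\dot\nabla,\dot\psi)\bigr)=\int_\Sigma B({*\psi}\wedge\dot\psi)=-\int_\Sigma B(\dot\psi\wedge{*\psi})=-dE(\dot\nabla,\dot\psi).
$$

\begin{thebibliography}{99}

\bibitem{BS} G.~Bellamy and T.~Schedler, \emph{Symplectic resolutions of character varieties}, Geom. Topol. {\bf 27} (2023).

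\bibitem{BH} Y.~Benoist and D.~Hulin, \emph{Cubic differentials and finite volume convex projective surfaces}, Geom. Topol. {\bf 17} (2013).

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Ch} L.~O.~Chekhov, \emph{Fool's crowns, trumpets, and Schwarzian}, arXiv preprint, November 2024.

\bibitem{CJ} S.~Choi and H.~Jung, \emph{The volumes of the Hitchin--Riemann moduli spaces are infinite}, arXiv preprint, 2024.

\bibitem{Cor} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. {\bf 28} (1988).

\bibitem{DH} J.~J.~Duistermaat and G.~J.~Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. {\bf 69} (1982).

\bibitem{EM} D.~B.~A.~Epstein and A.~Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. {\bf 111} (1987).

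\bibitem{FG} V.~V.~Fock and A.~B.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES {\bf 103} (2006).

\bibitem{Go84} W.~M.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. {\bf 54} (1984).

\bibitem{Go86} W.~M.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. {\bf 85} (1986).

\bibitem{GS} A.~B.~Goncharov and Z.~Sun, \emph{Exponential volumes of moduli spaces of hyperbolic surfaces}, arXiv:2411.01615.

\bibitem{GW} O.~Guichard and A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. {\bf 190} (2012).

\bibitem{Hi87} N.~J.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. {\bf 55} (1987).

\bibitem{Hi92} N.~J.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology {\bf 31} (1992).

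\bibitem{HS} Y.~Huang and Z.~Sun, \emph{McShane identities for higher Teichm\"uller theory and the Goncharov--Shen potential}, Mem. Amer. Math. Soc. {\bf 286} (2023).

\bibitem{La06} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. {\bf 165} (2006).

\bibitem{La07} F.~Labourie, \emph{Flat projective structures on surfaces and cubic holomorphic differentials}, Pure Appl. Math. Q. {\bf 3} (2007).

\bibitem{La08} F.~Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008).

\bibitem{LM} F.~Labourie and G.~McShane, \emph{Cross ratios and identities for higher Teichm\"uller--Thurston theory}, Duke Math. J. {\bf 149} (2009).

\bibitem{Lof} J.~Loftin, \emph{Affine spheres and convex $\mathbb{RP}^n$-manifolds}, Amer. J. Math. {\bf 123} (2001).

\bibitem{Lu} G.~Lusztig, \emph{Total positivity in reductive groups}, in: Lie Theory and Geometry, Progr. Math. {\bf 123} (1994).

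\bibitem{Mc} C.~T.~McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. {\bf 151} (2000).

\bibitem{Mir} M.~Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. {\bf 167} (2007).

\bibitem{MNS} G.~Moore, N.~Nekrasov, and S.~Shatashvili, \emph{Integrating over Higgs branches}, Comm. Math. Phys. {\bf 209} (2000).

\bibitem{SS} N.~Sagman and P.~Smillie, \emph{Unstable minimal surfaces in symmetric spaces of non-compact type}, arXiv preprint, 2022.

\bibitem{SW} D.~Stanford and E.~Witten, \emph{Fermionic localization of the Schwarzian theory}, JHEP {\bf 10} (2017), 008.

\bibitem{Sun} Z.~Sun, \emph{Volume of the moduli space of unmarked bounded positive convex $\mathbb{RP}^2$ structures}, arXiv preprint, 2020.

\bibitem{We} R.~A.~Wentworth, \emph{Energy of harmonic maps and Gardiner's formula}, Contemp. Math. {\bf 432} (2007).

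\bibitem{Zh} T.~Zhang, \emph{Degeneration of Hitchin representations along internal sequences}, Geom. Funct. Anal. {\bf 25} (2015).

\end{thebibliography}

\end{document}
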